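# Haagerup symmetry in a coset model of central charge 18/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Haagerup center was recently realized at central charge eight. It is shown here that the Haagerup fusion category acts on the coset model $(F_4)_1\times SU(2)_1/SU(2)_{13}$, which has central charge $18/5$ and fourteen sectors. The fixed subnet is completely rational, and its representation category is determined. The associated diagonal theory has exactly one relevant operator preserving both chiral Haagerup actions. The weight-two space of the fixed algebra is computed explicitly. It is spanned by two commuting Virasoro vectors of central charges $182/95$ and $32/19$. Neither is the conformal vector of a strongly rational subalgebra, so no further coset of the fixed algebra by such a subalgebra lowers the central charge.

## 1. Introduction

This paper asks at how small a central charge Haagerup symmetry can be established in a unitary rational conformal field theory. We first recall the known realizations, then state the result and its limits.

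Let $\mathcal H_3$ be the six-object Haagerup fusion category. Evans and Gannon [EG] proposed that its Drinfeld center $Z(\mathcal H_3)$ is the module category of a vertex operator algebra of central charge eight. Such algebras were constructed by Riesen [Ri], Huang [Hu] and Jiao [Ji]. Dong, Jiao and Xu [DJX] compared the constructions. Arhancet identified the representation category of the associated conformal net [Ar1] and studied a rank-six lattice model [Ar2].

Numerical work on lattice models points to a Haagerup-symmetric theory with central charge near $2$ [HLOTT, VLVWOHV]. We lower the established value to $18/5$, the smallest known to us, and show why the coset method stops there.

Let $V$ be Jiao's algebra. Its currents generate $A=L_{\mathfrak{sl}_2}(3,0)\otimes L_{\mathfrak{sl}_2}(13,0)$, and there are conformal inclusions
$$V\subset B=V_{E_6\oplus A_2}\subset E=V_{E_8}.$$
The extension $E$ is specified in Section 2. We study the commutants
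$$X=C_V(A),\qquad Y=C_E(A).$$
Both have central charge $8-\frac95-\frac{13}5=\frac{18}5$. Let $\mathcal E$ be the Deligne product of the integer-spin parts of the $\mathfrak{sl}_2$ categories at levels $3$ and $13$. It is modular of rank fourteen.

**Theorem 1.1.**

1. The algebra $Y$ is the commutant of $L_{\mathfrak{sl}_2}(13,0)$ in $L_{\mathfrak f_4}(1,0)\otimes L_{\mathfrak{sl}_2}(1,0)$. The embedding is diagonal and uses a subalgebra $\mathfrak{sl}_2\subset\mathfrak f_4$ of index $12$.
2. The nets $\mathcal A_X\subset\mathcal A_Y$ are completely rational, and
$$\operatorname{Rep}(\mathcal A_X)\simeq Z(\mathcal H_3)\boxtimes\mathcal E^{\rm rev},\qquad \operatorname{Rep}(\mathcal A_Y)\simeq\mathcal E^{\rm rev}.$$
The category $\mathcal H_3$ acts on $\mathcal A_Y$ with fixed subnet $\mathcal A_X$.
3. In the diagonal theory over $Y$, the non-identity relevant scalar operators invariant under both chiral actions form a one-dimensional space. Their scaling dimension is $8/5$.
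4. The space $X_2$ has dimension two. Its only Virasoro vectors are the conformal vector $\omega_X$ and two vectors $e,f$ with $e+f=\omega_X$. Their central charges are $182/95$ and $32/19$.
5. Every nontrivial strongly rational subalgebra of $X$ whose conformal vector lies in $X_2$ is conformal. Its commutant in $X$ is therefore trivial.

This result falls short of the main open problems in the subject. It does not realize a new exotic category, and it does not construct the theory near $c=2$. Part (5) concerns cosets of $X$ and is not a lower bound for all Haagerup-symmetric theories.

Part (2) combines the known realization with the coset theory of Goddard, Kent and Olive [GKO] and Xu [Xu]. Parts (3)–(5) rest on a multiplicity-one statement, which we derive from the common fixed point theorem of [DJX]. That statement reduces the calculation of $X_2$ to six linear equations.

Riesen found an analogous pair of Virasoro vectors in the commutant of central charge $170/41$ of his algebra; see [DJX, Section 4.5]. Virasoro vectors quadratic in currents, and their irrational spectra, go back to Halpern and Kiritsis [HK].

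Section 2 records the results we use. Section 3 identifies the coset, and Section 4 proves parts (2) and (3). Section 5 computes $X_2$, and Section 6 proves parts (4) and (5). Section 7 lists further questions. The appendix derives the matrix elements used in Section 5.

## 2. Notation and conventions

We fix the notation and state the earlier results on which the proofs depend.

Write $L(k)=L_{\mathfrak{sl}_2}(k,0)$, $r=\sqrt{13}$ and $\xi=i\sqrt3$. For a homogeneous vector $v$, the mode $v(n)$ lowers conformal weight by $n$. We label $\mathfrak{sl}_2$-modules by highest weight, which is twice the spin. A vector has *charge* $(m,n)$ if these are its weights for the two factors of $A$. The irreducible $A$-module with highest weight $(m,n)$ has lowest conformal weight
$$h(m,n)=\frac{m(m+2)}{20}+\frac{n(n+2)}{60}.$$

Unitary subalgebras of $E$ correspond to subnets of $\mathcal A_E$, and commutants correspond to coset subnets [CKLW, Section 7].

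We say that a unitary fusion category $\mathcal F$ *acts* on a completely rational net $\mathcal B$, with fixed subnet $\mathcal A$, if $\operatorname{Rep}(\mathcal A)\simeq Z(\mathcal F)\boxtimes\operatorname{Rep}(\mathcal B)$ and $\mathcal B$ is the extension of $\mathcal A$ by the canonical Lagrangian algebra of $Z(\mathcal F)$. The objects of $\mathcal F$ are then topological lines of the diagonal theory over $\mathcal B$.

### 2.1. Jiao's generators

We follow [DJX, Sections 4.3–4.4]. The roots $\alpha_1,\dots,\alpha_5$ form an $A_5$ chain in $E_6$, with $\alpha_6$ attached to $\alpha_3$. The roots $\alpha_7,\alpha_8$ span $A_2$. Let $q$ be the highest root of $E_6$, and put $\theta=\alpha_1+\dots+\alpha_5$.

The unitary structure satisfies $\|e^x\|^2=2^{-x_1+x_2-x_4+x_5-x_7+x_8}$. Put $\hat e^x=e^x/\|e^x\|$. The raising currents of levels $3$ and $13$ are
$$P^+=\sum_{i=1}^3\hat e^{\alpha_i+\alpha_{i+1}+\alpha_{i+2}},\qquad
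J^+=\sqrt2\sum_{i\in\{1,2,4,5,7,8\}}\hat e^{\alpha_i}+\hat e^q .$$

The algebra $V$ contains a weight-two highest weight vector $u=3u_{2,6}$ of charge $(2,6)$. Its coefficients are as follows.

| $x$ | coefficient of $\hat e^x$ |
|---|---|
| $\theta-\alpha_5+\alpha_7+\alpha_8$ | $(r-\xi)/\sqrt2$ |
| $\theta-\alpha_1+\alpha_7+\alpha_8$ | $(r+\xi)/\sqrt2$ |
| $\theta+\alpha_7$ | $(1+\xi)/\sqrt2$ |
| $\theta+\alpha_8$ | $(1-\xi)/\sqrt2$ |
| $\theta+\alpha_4$ | $(1-r\xi)/(2\sqrt2)$ |
| $\theta+\alpha_2$ | $(1+r\xi)/(2\sqrt2)$ |
| $\theta+q$ | $3$ |

### 2.2. Results used

**(R1)** [Hu, Ji; DJX, Sections 5 and 7] The algebra $V$ is a unitary subalgebra of $B$ with $V_1=A_1$. It contains a lattice exponential of weight four and charge $(3,13)$. Huang's algebra $U$ has $U_1=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, with levels $1$ and $39$.

The sum of the charge spaces of $V$ with $4\mid m+n$ is isomorphic to a conformal subalgebra of $U$. The isomorphism sends charge $(m,n)$ to charge $\bigl(\frac{m+n}4,\frac{13m-3n}4\bigr)$.

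**(R2)** [Ar1, Theorem 3.1] The net $\mathcal A_V$ is completely rational, with $\operatorname{Rep}(\mathcal A_V)\simeq Z(\mathcal H_3)$. One of the two holomorphic lattice extensions of $B$ is given by a Lagrangian algebra whose module category is $\mathcal H_3$. We take $E$ to be this extension.

**(R3)** A regular unitary conformal subalgebra of $E$ gives a subnet of finite index [Te, Corollary 4.24], as in [DJX, Section 10]. Complete rationality passes to finite-index subnets, finite-index extensions and tensor factors [Lo].

**(R4)** [Xu, Section 3] The diagonal subnet $SU(2)_{k+l}$ and its coset generate a subnet of finite index in $SU(2)_k\times SU(2)_l$.

**(R5)** [DNO, Theorem 3.6] Let $\mathcal C,\mathcal D$ be modular. A connected étale algebra in $\mathcal C\boxtimes\mathcal D$ that meets both factors trivially is the canonical algebra of a braid-reversing equivalence between fusion subcategories of $\mathcal C$ and $\mathcal D$.

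The proofs of (R1) and (R2) in the literature use computer calculations. Every additional calculation in this paper is given in the text.

## 3. The commutant of the level-three algebra

In this section we remove $L(3)$ from the two lattice algebras. What remains is a product of affine algebras, and this proves part (1).

Put
$$E_1^a=\hat e^{\alpha_1}+\hat e^{\alpha_4},\quad E_2^a=\hat e^{\alpha_2}+\hat e^{\alpha_5},\quad E_1^b=\hat e^{\alpha_7},\quad E_2^b=\hat e^{\alpha_8},\quad E^l=\hat e^q.$$
Up to scalars, these are the weight components of $J^+$ for the torus centralizing $L(3)$. They therefore commute with $L(3)$. With their adjoints $F_i^a,F_i^b,F^l$, they generate
$$R=L_{\mathfrak{sl}_3}(2,0)\otimes L_{\mathfrak{sl}_3}(1,0)\otimes L(1).$$
The labels $a,b,l$ refer to these three factors. In each copy of $\mathfrak{sl}_3$ put $E_3=[E_1,E_2]$.

The currents
$$J_a^+=\sqrt2(E^a_1+E^a_2),\qquad J_b^+=\sqrt2(E^b_1+E^b_2),\qquad J_l^+=E^l$$
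belong to $\mathfrak{sl}_2$-triples of levels $8,4,1$, and $J=J_a+J_b+J_l$.

**Proposition 3.1.** We have $C_B(L(3))=R$ and $C_E(L(3))=L_{\mathfrak f_4}(1,0)\otimes L(1)$.

*Proof.* The inclusion $L(3)\otimes L(1)\otimes L_{\mathfrak{sl}_3}(2,0)\subset V_{E_6}$ is conformal, since $\frac95+1+\frac{16}5=6$. The commutant of $L(3)$ in $V_{E_6}$ is thus a conformal extension of the last two factors.

The lowest weights of their irreducible modules are $\{0,\frac14\}$ and $\{0,\frac4{15},\frac35,\frac23\}$. Only the vacuum pair has an integral sum. The extension is therefore trivial, which gives the first equality.

Under these three Lie algebras, with modules denoted here by their dimensions,
$$\mathfrak e_6=(3,1,1)\oplus(1,3,1)\oplus(4,2,1)\oplus(1,1,8)\oplus(3,1,8)\oplus(2,2,8).$$
The first three summands form $\mathfrak g_2$ at level one. Its centralizer in $\mathfrak e_8$ is $\mathfrak f_4$ at level one, and contains both copies of $\mathfrak{sl}_3$.

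The inclusion $L(3)\otimes L(1)\otimes L_{\mathfrak f_4}(1,0)\subset E$ is conformal. The lowest weights for the last factor are $0$ and $\frac35$, so the same argument gives the second equality. ∎

The triple $J_a+J_b$ has index $12$ in $\mathfrak f_4$. Taking the commutant of $J$ proves Theorem 1.1(1).

## 4. The coset net and its sectors

We first derive two multiplicities from the comparison of $U$ and $V$. We then determine the representation category of $\mathcal A_X$ and its lightest invariant sector.

**Lemma 4.1.** The charge $(2,6)$ subspace of $V_2$ is $\mathbb Cu$. The charge $(0,8)$ subspace of $V_2$ is zero.

*Proof.* By (R1), these spaces embed in the subspaces of $U_2$ of charges $(2,2)$ and $(2,-6)$.

Decompose $U$ under its level-one factor. A weight-two vector with first charge $2$ is the tensor product of the raising current of that factor and a weight-one vector of its commutant. The latter vector belongs to the level-$39$ copy of $\mathfrak{sl}_2$. There the weight $2$ occurs once and the weight $-6$ does not occur. ∎

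**Lemma 4.2.** The net $\mathcal A_X$ is completely rational, and $\mathcal A_A\otimes\mathcal A_X$ has finite index in $\mathcal A_E$.

*Proof.* The commutant of $L(8)$ in $L_{\mathfrak{sl}_3}(2,0)$ has central charge $4/5$. By (R3), the conformal subalgebra
$$L(3)\otimes\mathrm{Vir}_{4/5}\otimes L(8)\otimes L(4)\otimes L(1)$$
gives a subnet of finite index. Two applications of (R4) show that $\mathcal A_A\otimes\mathcal A_Y$ has finite index in $\mathcal A_E$.

The vacuum-preserving conditional expectation onto $\mathcal A_V(I)$ satisfies a Pimsner–Popa inequality, since its index is finite. It maps $\mathcal A_A(I)\vee\mathcal A_Y(I)$ onto $\mathcal A_A(I)\vee\mathcal A_X(I)$. This inclusion therefore has finite index too. Now apply (R3). ∎

**Lemma 4.3.** The algebra $\widetilde A=C_V(X)$ is the extension of $A$ by the simple current $(3,13)$. Its representation category is $\mathcal E$.

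*Proof.* A vector of charge $(3,13)$ has Heisenberg energy at least $\frac9{12}+\frac{169}{52}=4$. The weight-four vector in (R1) is therefore annihilated by $\omega_X(0)$, and so lies in $\widetilde A$. It generates the simple current $(3,13)$.

At odd level, the $\mathfrak{sl}_2$ category is the product of its integer-spin part and a pointed category of rank two. The extension by $(3,13)$ removes both pointed factors and has category $\mathcal E$.

The only simple objects of $\mathcal E$ with trivial twist are $(0,0)$ and $(0,10)$. A further extension would thus give a nontrivial connected étale algebra in the $\mathfrak{sl}_2$ category of level $13$. There is no such algebra [KO]. ∎

*Proof of Theorem 1.1(2).* The algebras $\widetilde A$ and $X$ are mutual commutants in $V$. By Lemma 4.2 and (R5),
$$V=\bigoplus_\lambda M_\lambda\otimes N_\lambda .\tag{4.1}$$
Here $M_\lambda$ runs over the simple objects of a fusion subcategory of $\mathcal E$. The $N_\lambda$ form a braid-reversed copy of that subcategory in $\operatorname{Rep}(\mathcal A_X)$.

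Since $V_1=A_1$, the vector $u$ is an affine highest weight vector. Hence $\lambda=(2,6)$ occurs. Its tensor square contains $(2,0)$ and $(0,2)$, which generate $\mathcal E$. The sum (4.1) therefore runs over all of $\mathcal E$.

Müger's factorization theorem [Mü] gives $\operatorname{Rep}(\mathcal A_X)\simeq\mathcal D\boxtimes\mathcal E^{\rm rev}$ for a modular category $\mathcal D$. The algebra (4.1) is Lagrangian in $\mathcal E\boxtimes\mathcal E^{\rm rev}$. Induction
$$D\longmapsto\bigoplus_\lambda M_\lambda\otimes(N_\lambda\boxtimes D)$$
is consequently a braided equivalence $\mathcal D\simeq\operatorname{Rep}(\mathcal A_V)\simeq Z(\mathcal H_3)$.

Its inverse takes the multiplicity space of the vacuum module of $\widetilde A$. It thus sends the extension $E$ of $V$ to the extension $Y$ of $X$. By (R2), the latter is given by a Lagrangian algebra in $\mathcal D$ with module category $\mathcal H_3$. Its local modules in $\operatorname{Rep}(\mathcal A_X)$ form $\mathcal E^{\rm rev}$. ∎

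*Proof of Theorem 1.1(3).* The states invariant under both chiral actions form $\bigoplus_\lambda N_\lambda\otimes\overline{N_\lambda}$. We must find the nonvacuum $N_\lambda$ with lowest weight less than one.

For $\lambda=(m,n)$, the module $M_\lambda$ is the sum of the $A$-modules $(m,n)$ and $(3-m,13-n)$. All nonvacuum summands of (4.1) begin in weight at least two. The lowest weight of $N_\lambda$ is therefore at least
$$2-\min\{h(m,n),\,h(3-m,13-n)\}.$$

For $m\in\{0,2\}$ and $n\in\{0,2,\dots,12\}$, the minimum exceeds one only at $(0,8)$ and $(2,6)$. Its values there are $4/3$ and $6/5$.

By Lemma 4.1, the module $N_{(0,8)}$ begins in weight at least $3-\frac43>1$. The module $N_{(2,6)}$ has a one-dimensional lowest space of weight $4/5$. This gives the single operator of dimension $8/5$. ∎

## 5. The weight-two space

By Lemma 4.1, the zero mode of every element of $X_2$ has $u$ as an eigenvector. We show that this condition determines $X_2$.

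### 5.1. Invariant quadratic vectors

Let $\mathcal I\subset R_2$ be the space annihilated by the zero modes of $J$. Proposition 3.1 gives $X_2\subset\mathcal I$.

Let $t_a,t_b,t_l,t$ be the Sugawara vectors of $J_a,J_b,J_l,J$. Let $t_0$ be the conformal vector of $L_{\mathfrak{sl}_3}(2,0)$ minus $t_a$. The conformal vector of $R$ is $\omega_R=t_a+t_0+t_b+t_l$, and $\omega_X=\omega_R-t$.

Normalize spin currents of level $k$ by
$$[J^i(m),J^j(n)]=i\epsilon_{ijs}J^s(m+n)+\tfrac k2m\,\delta_{ij}\delta_{m+n,0}.$$
Put $x_{ab}=\sum_iJ_a^i(-1)J_b^i$, and define $x_{al}$ and $x_{bl}$ in the same way.

Let $\Omega=\sum_s g_s^a(-1)(g^s)^b$, where $(g_s)$ and $(g^s)$ are dual bases of $\mathfrak{sl}_3$ for the trace form. Then $y=2\Omega-x_{ab}$ is the corresponding contraction of the spin-two currents.

The space $R_1$ is the sum of three spin-one and two spin-two modules, so its symmetric square has nine invariants. The two invariants within the factor $b$ give proportional vectors, because $L(4)\subset L_{\mathfrak{sl}_3}(1,0)$ is conformal. Hence $\mathcal I$ has the following orthogonal basis.

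| vector | $t_a$ | $t_0$ | $t_b$ | $t_l$ | $x_{ab}$ | $x_{al}$ | $x_{bl}$ | $y$ |
|---|---|---|---|---|---|---|---|---|
| squared norm | $6/5$ | $2/5$ | $1$ | $1/2$ | $24$ | $6$ | $3$ | $40$ |

### 5.2. The vector $u$ in current coordinates

Put
$$k_3=\hat e^\theta,\qquad k_2=F_1^a(0)k_3,\qquad k_1=-F_2^a(0)k_3,\qquad s_i=E_i^a(-1)k_3\quad(i=1,2).$$
Under the first copy of $\mathfrak{sl}_3$, the $k_i$ transform like the root vectors $E_i$. We abbreviate $E(-1)k$ to $kE$. The following six vectors are orthonormal:
$$v_1=\frac{s_1+s_2}{\sqrt2},\qquad v_2=\frac{k_3(E_1^b+E_2^b)}{\sqrt2},\qquad v_3=k_3E^l,$$
$$v_4=\frac{(k_1+k_2)E_3^b}{\sqrt2},\qquad v_5=\frac{s_1-s_2}{\sqrt2},\qquad v_6=\frac{k_3(E_1^b-E_2^b)-(k_1-k_2)E_3^b}2 .$$

**Lemma 5.1.** Up to an overall sign,
$$u=\tfrac12v_1+v_2-3v_3+rv_4-\tfrac12r\xi\,v_5+\sqrt2\,\xi\,v_6 .\tag{5.1}$$

*Proof.* Up to signs, the seven vectors
$$k_1E_3^b,\quad k_2E_3^b,\quad k_3E_1^b,\quad k_3E_2^b,\quad s_1,\quad s_2,\quad k_3E^l$$
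are the normalized exponentials of Section 2.1, in the listed order. Let $c_1,\dots,c_7$ be the coefficients of $u$ in these vectors. They agree with the table up to signs.

We have $J^+(0)u=0$. Also $J^-(1)u=0$, since it is a vector of $V_1$ of charge $(2,4)$. These two equations read
$$-c_1+c_2-c_3+c_4=0,\qquad \sqrt2(c_3+c_4+c_5+c_6)+c_7=0.$$

The numbers $1,r,\xi,r\xi$ are linearly independent over $\mathbb Q$. The first equation therefore forces the first four signs to agree, and we take them to be positive. The second then forces positive signs for $c_5,c_6$, and $c_7=-3$. This is (5.1). ∎

### 5.3. The eigenvector equations

Let $S_{ij}$ be the symmetric matrix with entries $1$ in positions $(i,j)$ and $(j,i)$, and zeros elsewhere. The appendix shows that the zero modes have the following matrix elements between $v_1,\dots,v_6$:
$$\begin{aligned}
t_a&:\ \tfrac15\operatorname{diag}(8,3,3,1,6,3), & t_0&:\ \tfrac25\operatorname{diag}(0,0,0,1,1,0),\\
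t_b&:\ \operatorname{diag}(0,1,0,1,0,1), & t_l&:\ \operatorname{diag}(0,0,1,0,0,0),\\
x_{ab}&:\ \operatorname{diag}(0,2,0,2,0,0)+2S_{12}, & x_{al}&:\ \operatorname{diag}(0,0,2,0,0,0)+S_{13},\\
x_{bl}&:\ S_{23}, & y&:\ 2S_{24}-2S_{14}+2\sqrt2\,S_{56}.
\end{aligned}\tag{5.2}$$
Define
$$W=-\frac{55}{36}t_a+\frac{65}{12}t_0-\frac23t_l+\frac{13}{36}x_{ab}+\frac{29}{18}x_{al}-\frac{26}9x_{bl}-\frac r4\,y .\tag{5.3}$$

**Proposition 5.2.** We have $X_2=\mathbb C\omega_X\oplus\mathbb CW$.

*Proof.* Write an element of $\mathcal I$ as
$$z=z_1t_a+z_2t_0+z_3t_b+z_4t_l+z_5x_{ab}+z_6x_{al}+z_7x_{bl}+z_8y.$$
If $z\in V$, Lemma 4.1 gives $z(0)u=\mu u$ for some $\mu$. Pairing with $v_1,\dots,v_6$ gives
$$\begin{aligned}
\tfrac45z_1+2z_5-3z_6-2rz_8&=\mu/2,\\
\tfrac35z_1+z_3+3z_5-3z_7+2rz_8&=\mu,\\
\tfrac35z_1+z_4+\tfrac{11}6z_6-\tfrac13z_7&=\mu,\\
\tfrac15z_1+\tfrac25z_2+z_3+2z_5+z_8/r&=\mu,\\
\tfrac65z_1+\tfrac25z_2-8z_8/r&=\mu,\\
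\tfrac35z_1+z_3-rz_8&=\mu .
\end{aligned}$$

Given $z_1,z_3,z_8$, these equations successively determine $\mu,z_2,z_5,z_7,z_6,z_4$. The solution space therefore has dimension three. It contains $\omega_R$ and $t$, which lie in $V$ and have $z_8=0$. Substitution shows that it also contains $W$, with $\mu=7/3$.

To prove $W\in V$, it is enough to find an element of $V\cap\mathcal I$ with $z_8\ne0$. Let $z$ be the orthogonal projection of $y$ onto $V$. The projection commutes with the modes of $V$, so $z\in\mathcal I$.

By skew-symmetry, the modes of vectors in $V^\perp$ map $V$ into $V^\perp$. Equations (5.1) and (5.2) thus give
$$(z(0)u,u)=(y(0)u,u)=4r-2r-12r=-10r\ne0.$$
Hence $z\ne0$, and $40z_8=(z,y)=\|z\|^2\ne0$. It follows that $V\cap\mathcal I=\operatorname{span}\{\omega_X,t,W\}$.

The vector $x_{ab}$ satisfies $x_{ab}(0)J_a=4J_b$ and $x_{ab}(0)J_b=2J_a$. The analogous formulas for $x_{al}$ and $x_{bl}$ again use half the level of the input current. On $(J_a^i,J_b^i,J_l^i)$, the operator $W(0)$ consequently has matrix
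$$\begin{pmatrix}-55/36&13/18&29/36\\ 13/9&0&-13/9\\ 58/9&-52/9&-2/3\end{pmatrix}.\tag{5.4}$$

Its row sums vanish, so $W(0)J^i=0$. Since $W$ is quasi-primary and invariant under the zero modes, skew-symmetry shows that $W$ commutes with $J$. Thus $W\in X$. Since $t\notin X$, the proposition follows. ∎

## 6. The two Virasoro vectors

We compute the product on $X_2$ and find its idempotents. Their action on the currents of $B$ then excludes any further strongly rational subalgebra.

*Proof of Theorem 1.1(4).* Since $X_1=0$, the product $v\cdot w=v(0)w$ on $X_2$ is commutative. The Virasoro vectors are the nonzero solutions of $v\cdot v=2v$ [Mi].

The norms in Section 5.1 give $(W,\omega_R)=0$. Also $(W,t)=0$, because $W\in X$. Hence $(W,\omega_X)=0$. The same norms give
$$\|W\|^2=\frac{605+2535+48+676+3364+5408+7020}{216}=91 .$$

By Proposition 5.2, we may write $W\cdot W=\beta W+\gamma\,\omega_X$. Pairing with $\omega_X$, whose squared norm is $9/5$, gives $\gamma=910/9$.

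To find $\beta$, compare coefficients of $y$. The automorphism of the factor $b$ that negates its spin-two currents sends $y$ to $-y$ and fixes the other seven basis vectors. Only products containing $y$ exactly once can therefore contribute. These are
$$t_a\cdot y=\tfrac35y,\qquad t_0\cdot y=\tfrac25y,\qquad t_b\cdot y=y,\qquad x_{ab}\cdot y=-6y,$$
while $t_l,x_{al},x_{bl}$ annihilate $y$. The value $-6$ is the eigenvalue of $\sum_iJ_a^i(0)J_b^i(0)$ on the singlet of two spin-two modules. Hence
$$\beta=2\left(-\tfrac{11}{12}+\tfrac{13}6-\tfrac{13}6\right)=-\tfrac{11}6 .$$

The polynomial $2s^2-\beta s-\gamma$ has the distinct roots $20/3$ and $-91/12$. The algebra $X_2$ is therefore a product of two copies of $\mathbb C$. Its only Virasoro vectors other than $\omega_X$ are
$$e=\frac{91\,\omega_X+12W}{171},\qquad f=\frac{80\,\omega_X-12W}{171}.\tag{6.1}$$
Their central charges are
$$2(e,\omega_X)=\frac{182}{95},\qquad 2(f,\omega_X)=\frac{32}{19}.\qquad ∎$$

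*Proof of Theorem 1.1(5).* The characteristic polynomial of (5.4) is
$$s\left(s^2+\frac{79}{36}s-\frac{2197}{162}\right).$$
Its nonzero roots are $(-79\pm27\sqrt{105})/72$.

The corresponding eigenvectors in $B_1$ are orthogonal to $J$. They are therefore affine primaries of spin one for $L(13)$. The operator $\omega_X(0)$ acts on them by $1-\frac2{15}$. By (6.1), both $e(0)$ and $f(0)$ have irrational eigenvalues on $B_1$.

Let $S\subset X$ be a nontrivial strongly rational subalgebra with conformal vector $v\in X_2$. By regularity [ABD], the weak $S$-module $B$ is a direct sum of irreducible ordinary modules. Their conformal weights are rational [DLM]. Thus $v$ is neither $e$ nor $f$.

Part (4) now gives $v=\omega_X$. A vector commuting with $S$ then has conformal weight zero, so $C_X(S)=\mathbb C\mathbf 1$. ∎

## 7. Further questions

We indicate what remains open after the reduction to central charge $18/5$.

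The central charge $182/95\approx1.916$ is close to the value observed numerically. Theorem 1.1(5) shows that $e$ is not the stress tensor of a strongly rational subalgebra. We have no evidence that it belongs to a modular invariant theory of any kind.

The operator of dimension $8/5$ gives a perturbation preserving both Haagerup actions. More perturbations become available if only a diagonal action is preserved. It is not known whether one of them flows to the theory seen on the lattice.

Wang, Huang and Lee [WHL] report further exotic subalgebras of lattice vertex operator algebras, identified under a completeness hypothesis for a database of modular data. One has central charge six and contains $\mathfrak g_2$ at level two. Its affine commutant has central charge $4/3$, and would be a natural next case to analyze.

## Appendix. The matrix elements

This appendix derives (5.2) from the current commutation relations.

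**Sugawara vectors.** The vectors $k_3$ and $k_1-k_2$ have spin two under $J_a$, while $k_1+k_2$ has spin one. Their $t_a$-weights are $3/5$, $3/5$ and $1/5$. Each has weight $3/5$ for $t_a+t_0$.

We have $v_1=\frac12J_a^+(-1)k_3$, so its $t_a$-weight is $8/5$. The vector $v_5$ is annihilated by $J_a^+(0)$ and $J_a^-(1)$. It is an affine primary of spin three, of weight $6/5$. These values give the matrices of $t_a$ and $t_0$. The operators $t_b(0)$ and $t_l(0)$ count the currents from their respective factors.

**Spin contractions.** The zero-mode term $\sum_iJ_a^i(0)J_b^i(0)$ acts on a vector of total spin three by
$$\tfrac12\bigl(12-j_a(j_a+1)-j_b(j_b+1)\bigr).$$
For $v_2,v_4,v_6$, the pairs $(j_a,j_b)$ are $(2,1),(1,2),(2,2)$. This gives the diagonal entries $2,2,0$. The same formula gives the entry $2$ of $x_{al}$ on $v_3$.

The vectors $J_a^+(-1)k_3$, $J_b^+(-1)k_3$ and $J_l^+(-1)k_3$ equal $2v_1$, $2v_2$ and $v_3$. The terms exchanging a current between two factors have matrix element equal to half the product of the corresponding norms. This gives $2S_{12}$, $S_{13}$ and $S_{23}$.

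**The vector $y$.** On a product of two adjoint modules of $\mathfrak{sl}_3$, the zero-mode part of $\Omega(0)$ acts by $2$ on the $27$-dimensional summand. It acts by $0$ on the two $10$-dimensional summands. For $i=1,2$, it therefore sends each of $k_iE_3^b$ and $k_3E_i^b$ to their sum.

The exchange term sends $k\,g^b$ to $g^a(-1)k$. Applying $F_1^a(0)$ and $F_2^a(0)$ to the relation $E_3^a(-1)k_3=0$ gives $E_3^a(-1)k_i=-s_i$. The exchange term thus sends
$$v_2\mapsto v_1,\qquad v_4\mapsto-v_1,\qquad v_6\mapsto\sqrt2\,v_5.$$

Including the adjoint term, the matrix of $\Omega(0)$ is
$$\operatorname{diag}(0,1,0,1,0,0)+S_{24}+S_{12}-S_{14}+\sqrt2\,S_{56}.$$
The identity $y=2\Omega-x_{ab}$ completes the derivation.
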